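\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\sos}{\operatorname{sos}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}

\title{Robust Mean Estimation and Clustering\\ under Finite Moments via Tensor Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much a polynomial-time estimator can gain from finitely many bounded moments when nothing else is known about the distribution. Let $q\ge4$ be even and $\gamma>0$ be arbitrary. For outlier-robust mean estimation with unknown covariance, we achieve error $d^\gamma\eps^{1-1/q}$ plus a subgaussian confidence term. For mixtures of $K$ isotropic distributions of equal weight, we cluster at separation $K^{1/q+\gamma}$, whatever the dimension. Both exponents are statistically optimal up to $\gamma$. We also give low-degree evidence that odd and fractional moments are of no further use for mean estimation, over a range of polynomially small $\eps$. The algorithms rest on a proof that every bound on $q$-th moments has a constant-degree sum-of-squares certificate, up to a factor $d^\gamma$.
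\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

Suppose that we wish to estimate the mean $\mu$ of a distribution on $\R^d$ from samples, some of which have been tampered with. We use the following standard model.

\begin{definition}[Strong Contamination]
An \emph{$\eps$-corrupted sample} of size $n$ is obtained from $n$ independent draws by an adversary who sees them all and then overwrites at most $\eps n$ of them.
\end{definition}

Say that a distribution is \emph{$(k,\sigma)$-bounded} if $\E|\ip{X-\mu,v}|^k\le\sigma^k$ for every unit vector $v$. With enough samples, the best possible error for this class is of order $\sigma\eps^{1-1/k}$. Diakonikolas, Kane and Pensia~\cite{DKP20} attained it in polynomial time, with subgaussian confidence, for $k=2$. They also attained it for $k\ge4$, provided that the covariance is a multiple of the identity.

That proviso is substantial. Without it, one needs to check that a reweighted data set has bounded $k$-th moments, which means approximating the $2\to k$ norm of a matrix. Sum-of-squares algorithms therefore \emph{assume} that the moment bound has a low-degree proof~\cite{HL18,KSS18}. The same assumption underlies their guarantees for clustering mixtures. Hopkins and Li~\cite{HL19} gave evidence that it cannot be dropped at no cost. This leaves the following question.
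\begin{center}
\emph{What accuracy can be reached in polynomial time\\ when a moment bound is the only assumption?}
\end{center}
For even $q\ge4$, the best published error is $\min\{\sqrt\eps,\ d^{1/4-1/(2q)}\eps^{1-1/q}\}$, due to Hopkins and Tiegel~\cite{HT26}. They ask whether the exponent of $d$ in their approximation of the $2\to q$ norm can be made arbitrarily small.

\subsection{Our Contributions}

\begin{itemize}
\item We give a polynomial-time robust mean estimator for all $(q,\sigma)$-bounded distributions. Its error is optimal up to $d^\gamma$ (Theorem~\ref{thm:mean}).
\item For real $k$, we prove a low-degree lower bound that matches this error when $q$ is the largest even integer not exceeding $k$ (Theorem~\ref{thm:lower}).
\item We cluster mixtures of arbitrary isotropic $(q,\sigma)$-bounded distributions at a nearly optimal separation that does not depend on $d$ (Theorem~\ref{thm:cluster}).
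\end{itemize}

\paragraph{Basic Notation.}
We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_F$ for the Frobenius norm of a tensor. Projections are orthogonal. The set $\Delta_{n,\eps}$ consists of the probability vectors on $[n]$ with entries at most $1/((1-\eps)n)$. Constants, including exponents of running times, may depend on $q,k,a$ and $\gamma$. As is customary, we treat semidefinite programs as exactly solvable.

\paragraph{Sum-of-Squares Certificates.}
A \emph{pseudo-expectation of degree $L$} is a linear functional $\pE$ on polynomials of degree at most $L$, with $\pE1=1$, that is nonnegative on squares. For a form $f$ of even degree $q$ and an even $L\ge q$, let
\[
\sos_L(f)=\min\bigl\{\lambda:\ \|u\|^{L-q}\bigl(\lambda\|u\|^q-f(u)\bigr)\text{ is a sum of squares}\bigr\}.
\]
This is an upper bound on $\max_{\|u\|=1}f(u)$, and it is nonincreasing in $L$. By semidefinite duality, it is the maximum of $\pE f$ over pseudo-expectations of degree $L$ that vanish on multiples of $\|u\|^2-1$.

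\paragraph{Our Results.}
We begin with mean estimation. The algorithm needs no information about $\sigma$ or the covariance.

\begin{theorem}\label{thm:mean}
Fix an even $q\ge4$ and $\gamma>0$. There are $c,C>0$ and a polynomial-time algorithm with the following guarantee. Let $\tau\le1/2$, $\eps+\log(1/\tau)/n\le c$ and $n\ge Cd^q\log(d/\eps)/\eps^2$. Given $\eps$, $\tau$ and an $\eps$-corrupted sample of size $n$ from a $(q,\sigma)$-bounded distribution, it returns $\widehat\mu$ such that, with probability at least $1-\tau$,
\[
\|\widehat\mu-\mu\|\le C\sigma\Bigl(d^\gamma\eps^{1-1/q}+\sqrt{\log(1/\tau)/n}\Bigr).
\]
\end{theorem}

If $\eps\le d^{-a}$ for some fixed $a>0$, the first term can be made $\eps^{1-1/q-\gamma'}$ for any $\gamma'>0$. When $\eps$ is a constant, the theorem does not improve on $\sqrt\eps$.

A $(k,\sigma)$-bounded distribution is $(q,\sigma)$-bounded for $q\le k$, so Theorem~\ref{thm:mean} applies to real $k\ge4$ after rounding down. The next result indicates that this rounding is unavoidable. For a test of a null distribution $\mathbb Q$ against $\mathbb P$, the \emph{degree-$D$ advantage} is the supremum of $|\E_{\mathbb P}f-\E_{\mathbb Q}f|/\sqrt{\operatorname{Var}_{\mathbb Q}f}$ over polynomials $f$ of degree at most $D$.

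\begin{theorem}\label{thm:lower}
Let $k\ge2$ be real and let $q$ be the largest even integer with $q\le k$. Fix $0<a<q(q+2-k)/8$ and set $\eps=d^{-a}$. There are $c>0$ and a testing problem on $\lceil d^{k/2}\rceil$ points of $\R^d$ such that:
\begin{enumerate}
\item Its degree-$d^c$ advantage tends to $0$.
\item Suppose that an estimator uses polynomial time and samples, and has error at most $c\sigma\eps^{1-1/q}$ with probability $0.99$ on $\eps$-corrupted samples from every $(k,\sigma)$-bounded distribution. Then the problem can be solved in polynomial time with error probability at most $0.03$, for large $d$.
\end{enumerate}
\end{theorem}

Vanishing low-degree advantage is widely used as evidence of hardness~\cite{KWB19}, but it is not a lower bound against all algorithms. Granting it, the two theorems identify the polynomial-time exponent of $\eps$ in this range as $1-1/q$. For example, five moments give the same exponent as four.

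For mixtures, the dimension can be removed from the guarantee.

\begin{theorem}\label{thm:cluster}
Fix an even $q\ge4$ and $\gamma>0$. There is a constant $C$ with the following property. Consider a mixture of $K$ distributions on $\R^d$ with weights at least $\alpha$. Suppose that each component has identity covariance and is $(q,\sigma)$-bounded, and that the means are pairwise at distance at least
\[
\Delta=C\sigma\alpha^{-1/q-\gamma}.
\]
Given $K,\alpha,\sigma$, an algorithm using $\mathrm{poly}(d\sigma/\alpha)$ samples and time finds, with probability $0.9$, every mean to within $\Delta/10$. Assignment to the nearest estimate then mislabels at most $1\%$ of each component.
\end{theorem}

The components need not be related to each other in any way. The exponent $1/q$ is optimal. To see this, let $h=K^{1/q}$ and let component $j$ be the law of $h(e_j\pm e_i)+G$ in $\R^K$. Here the sign and the index $i$ are uniform, and $G$ is Gaussian with covariance $(1-h^2/K)I$. The components are isotropic and $(q,O(1))$-bounded, with means $\sqrt2h$ apart. Since $e_j+e_i$ is equally likely under components $i$ and $j$, every rule errs with probability at least $(1-1/K)/4$.

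Both algorithms use the following certificate.

\begin{theorem}\label{thm:cert}
For every even $q\ge2$ and $\gamma>0$ there are $C$ and $L$ such that, for all $a_1,\dots,a_n\in\R^d$, the form $f(u)=\sum_i\ip{a_i,u}^q$ satisfies
\[
\sos_L(f)\le Cd^{\gamma}\max_{\|u\|=1}f(u).
\]
\end{theorem}

\subsection{Related Work}

Certificates with no loss in the dimension are known under a Poincar\'e inequality~\cite{KSS18}, for subgaussian distributions~\cite{DHPT25} and for log-concave distributions~\cite{Sto26}. For general distributions, Hopkins and Tiegel~\cite{HT26} lose $d^{1/4-1/(2q)}$ in the $2\to q$ norm. They also observe, using~\cite{HNW19}, that the degree in a statement like Theorem~\ref{thm:cert} must grow as $\gamma\to0$. The complexity of hypercontractive norms was first studied systematically in~\cite{BBHKSZ12}.

For mixtures with only bounded moments, the known separations are $\sqrt K$~\cite{DKKLT22} and $d^{1/4-1/(2q)}K^{2/q}$~\cite{HT26}. Liu and Li~\cite{LL22} reach polylogarithmic separation for translates of a single Poincar\'e distribution.

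Several of our ingredients are borrowed. Multiplicativity of hypercontractive norms under tensor products is classical; see~\cite{BGGLT23} for its use in complexity theory. The minimax argument of Section~\ref{sec:mean} follows~\cite{DKP20}. The minimum-norm pseudo-expectation and its rounding in Section~\ref{sec:cluster} are from~\cite{KKK19,RY20}. The spectral projection is from~\cite{VW04}, and the pruning of the list is modeled on~\cite{DKKLT22}. The hard instance is a hidden-direction construction in the style of~\cite{DKS17}.

\subsection{Organization}

Section~\ref{sec:cert} proves Theorem~\ref{thm:cert}. Sections~\ref{sec:mean} and~\ref{sec:cluster} contain the algorithms for mean estimation and clustering. Section~\ref{sec:lower} proves the lower bound. Appendix~\ref{app:tools} collects elementary facts about pseudo-expectations.

\section{Certificates for Finite Moments}\label{sec:cert}

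\paragraph{Problem Setting.}
Throughout this section $q$ is fixed, and $p$ is the smallest power of two with $p\ge q$. Call a finite family $(b_i)$ in a Euclidean space $V$ \emph{bounded} if $\sum_i\ip{b_i,v}^q\le\|v\|^q$ for all $v\in V$. After scaling, the family $(a_i)$ in Theorem~\ref{thm:cert} is bounded.

\begin{definition}
A tensor $T\in V_1\otimes\dots\otimes V_q$ is \emph{admissible} if $T=\sum_ib_{i,1}\otimes\dots\otimes b_{i,q}$, where $(b_{i,j})_i$ is bounded for each $j$. We regard $T$ as a multilinear form and write $D_j=\dim V_j$ and $D=\prod_jD_j$.
\end{definition}

Cauchy--Schwarz bounds the pseudo-expectation of $T$ by its Frobenius norm. This is efficient when the arguments of $T$ are well spread out, and wasteful otherwise. We measure spread on a scale $t\in[0,1/2]$, where $t=1/2$ is what Cauchy--Schwarz requires and $t=0$ imposes no condition beyond bounded norm. We then lower $t$ in small steps, one argument at a time. In each step, an argument that is not spread out is replaced by its most concentrated part, which lives in a tensor power.

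A \emph{polynomial vector} is a polynomial map from $\R^d$ to a Euclidean space $V$. Given $\pE$, the spread of such a vector $x$ is measured by
\[
N_{t,M}(x)=\max_{1\le m\le M}\ \max_{\Pi\ne0}\left(\frac{\pE\|\Pi x^{\otimes m}\|^2}{(\rank\Pi)^t}\right)^{1/(2m)},
\]
where $\Pi$ ranges over projections on $V^{\otimes m}$. This is nondecreasing in $M$. If $\Pi$ is such a projection and we view $\Pi x^{\otimes m}$ as a vector in its range, then
\begin{equation}\label{eq:power}
N_{t,M}(\Pi x^{\otimes m})\le N_{t,mM}(x)^m ,
\end{equation}
because every subspace of $(\operatorname{range}\Pi)^{\otimes m'}$ is a subspace of $V^{\otimes mm'}$.

Fix $\delta=1/(2J)$ for a positive integer $J$. The inequalities that we propagate are as follows.

\begin{definition}
For $t\in\{0,\delta,\dots,1/2\}$ and $0\le l\le q$, set
\[
W_{j,M}(x)=\begin{cases}D_j^{\delta/2}\,N_{t,M}(x),&j\le l,\\[2pt] D_j^{\delta}\,N_{t+\delta,M}(x),&j>l.\end{cases}
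\]
Statement $S(t,l)$ says that for every $\beta>0$ there are $C,M,L$, depending only on $q,\delta,\beta$, such that
\begin{equation}\label{eq:S}
\pE\,T(x_1,\dots,x_q)\le C\,D^\beta\,\|T\|_F^{2t}\prod_{j=1}^qW_{j,M}(x_j)
\end{equation}
for all admissible $T\neq0$, all $e\ge1$, all polynomial vectors $x_j\in V_j$ of degree at most $e$, and all $\pE$ of degree at least $Le$.
\end{definition}

\subsection{Controlling the Frobenius Norm}

This is the only place where the moment bound is used.

\begin{lemma}\label{lem:cap}
Admissibility is preserved by taking tensor powers and by projecting one factor onto a subspace. Every admissible tensor satisfies $\|T\|_F\le D^{1/4}$.
\end{lemma}

\begin{proof}
The claim about projections is immediate. For tensor powers, let $(b_i)$ and $(b'_{i'})$ be bounded, and let $\Phi$ be a matrix with rows $\Phi_s$. By the triangle inequality in $\ell_{q/2}$,
\[
\sum_{i,i'}\ip{b_i,\Phi b'_{i'}}^q\le\sum_{i'}\Bigl(\sum_s\ip{\Phi_s,b'_{i'}}^2\Bigr)^{q/2}\le\Bigl(\sum_s\|\Phi_s\|^2\Bigr)^{q/2}=\|\Phi\|_F^q .
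\]
So $(b_i\otimes b'_{i'})$ is bounded. Taking $\Phi=I$ gives $\sum_{i,i'}\ip{b_{i,j},b_{i',j}}^q\le D_j^{q/2}$. H\"older's inequality now yields
\[
\|T\|_F^2=\sum_{i,i'}\prod_j\ip{b_{i,j},b_{i',j}}\le\prod_jD_j^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:base}
$S(1/2,q)$ holds. For $t\le1/2-\delta$, $S(t+\delta,q)$ implies $S(t,0)$.
\end{lemma}

\begin{proof}
The second claim follows from $\|T\|_F^{2\delta}\le\prod_jD_j^{\delta/2}$.

For the first, we have $\pE\,T(x_1,\dots,x_q)\le\|T\|_F\,\|\pE\,x_1\otimes\dots\otimes x_q\|_F$. Let $x_j'$ denote $x_j$ in a second set of variables, and let $\rho_j=\pE\,x_j^{\otimes p/2}(x_j^{\otimes p/2})^T$. By Fact~\ref{fact:pe}(i) and (ii),
\[
\|\pE\,x_1\otimes\dots\otimes x_q\|_F^2=(\pE\otimes\pE)\prod_j\ip{x_j,x_j'}\le\prod_j\bigl((\pE\otimes\pE)\ip{x_j,x_j'}^p\bigr)^{1/p}=\prod_j\|\rho_j\|_F^{2/p}.
\]
Put $N_j=N_{1/2,p/2}(x_j)$. The matrix $\rho_j$ is positive semidefinite, and its $r$ largest eigenvalues sum to at most $N_j^p\sqrt r$. Its $r$-th eigenvalue is therefore at most $N_j^p/\sqrt r$, and
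\[
\|\rho_j\|_F^2\le N_j^{2p}(1+p\log D_j).
\]
The logarithms are absorbed in $CD^\beta$.
\end{proof}

\subsection{Controlling One Argument}

\begin{lemma}\label{lem:step}
For $t\le1/2-\delta$ and $l<q$, $S(t,l)$ implies $S(t,l+1)$.
\end{lemma}

\begin{proof}
To lighten notation, we relabel the arguments so that the one whose weight changes is the first. Put $s=t+\delta$. Let $\beta>0$, and let $C\ge1$, $M\ge2$ and $L$ be constants for which $S(t,l)$ holds with this $\beta$. Put
\[
H=\lceil1/\beta\rceil,\qquad M'=pM^H,\qquad R=\prod_{j\ne1}W_{j,M'}(x_j),\qquad g=T(\cdot,x_2,\dots,x_q)\in V_1 .
\]
We will prove $S(t,l+1)$ with parameters $3\beta$ and $M'$. Every polynomial below has degree at most a constant times $e$, so a large enough constant $L'$ makes all steps valid.

Let $A$ be the matrix of $T$ with rows indexed by $V_1$. List the eigenvectors of $AA^T$ in decreasing order of eigenvalue. For $1\le2^b\le D_1$, let $Q_b$ project onto those with indices in $[2^b,2^{b+1})$. Then $\rank Q_b\le2^b$, and the eigenvalues on its range are at most $\lambda_b=\|T\|_F^2/2^b$. View $g_b=Q_bg$ as a vector in that range. We claim that
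\begin{equation}\label{eq:claim}
N_{s,1}(g_b)\le C\,D^{2\beta}\lambda_b^t\,R .
\end{equation}
Given the claim, Cauchy--Schwarz gives
\begin{align*}
\pE\ip{x_1,g}&\le\sum_b\bigl(\pE\|Q_bx_1\|^2\bigr)^{1/2}\bigl(\pE\|g_b\|^2\bigr)^{1/2}\\
&\le\sum_b2^{bt/2}N_{t,1}(x_1)\cdot2^{bs/2}\,CD^{2\beta}\lambda_b^tR\\
&\le C(1+\log_2D_1)\,D^{2\beta}\,\|T\|_F^{2t}\,D_1^{\delta/2}N_{t,1}(x_1)\,R,
\end{align*}
which proves the lemma.

It remains to prove~\eqref{eq:claim}. Fix $b$, write $\lambda=\lambda_b$, and set $G_i=N_{s,M^i}(g_b)$ for $0\le i\le H$. This sequence is nondecreasing. We may assume that $G_0>\lambda^tR$, since otherwise the claim holds.

\paragraph{Finding a stable power.}
The vector $g_b^{\otimes m}$ is the image of $(x_2\otimes\dots\otimes x_q)^{\otimes m}$ under a linear map of norm at most $\|T\|_F^m$. Hence, for $m\le M^H$, Fact~\ref{fact:pe}(ii) gives
\[
\pE\|g_b^{\otimes m}\|^2\le\|T\|_F^{2m}\prod_{j\ne1}\bigl(\pE\|x_j\|^{2mp}\bigr)^{1/p}\le\bigl(\|T\|_F\,D^{1/4}R\bigr)^{2m}.
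\]
The last step takes $\Pi=I$ in the definition of $N$ and uses $t,s\le1/2$. By Lemma~\ref{lem:cap},
\[
\|T\|_F=(2^b\lambda)^t\,\|T\|_F^{1-2t}\le\lambda^tD^{3/4}.
\]
So $G_H\le D\lambda^tR\le DG_0$, and some $i<H$ satisfies
\begin{equation}\label{eq:stable}
G_{i+1}\le D^\beta G_i .
\end{equation}

\paragraph{Applying the hypothesis.}
Let $m\le M^i$ and a projection $\Pi$ of rank $r$ attain the maximum that defines $G_i$. The range of $\Pi$ lies in that of $Q_b^{\otimes m}$. Let $y=\Pi g^{\otimes m}$, and let $T'$ be $T^{\otimes m}$ with its first factor projected onto the range of $\Pi$. Then $T'$ is admissible, the product of its dimensions is at most $D^m$, and
\[
\|T'\|_F^2=\tr\bigl(\Pi(AA^T)^{\otimes m}\bigr)\le\lambda^mr,\qquad
\pE\,T'(y,x_2^{\otimes m},\dots,x_q^{\otimes m})=\pE\|y\|^2=r^sG_i^{2m}.
\]
By~\eqref{eq:power}, we have $N_{s,M}(y)\le G_{i+1}^m$, and the weights of the other arguments have product at most $R^m$. Applying $S(t,l)$ to $T'$ gives
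\[
r^sG_i^{2m}\le C\,D^{m\beta}\,(\lambda^mr)^t\,r^\delta\,G_{i+1}^m\,R^m .
\]
The powers of $r$ cancel because $s=t+\delta$. Taking $m$-th roots and using~\eqref{eq:stable}, we obtain $G_0\le G_i\le CD^{2\beta}\lambda^tR$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cert}}

Starting from $S(1/2,q)$, finitely many applications of Lemmas~\ref{lem:base} and~\ref{lem:step} give $S(0,q)$. Scale $f$ so that its maximum on the sphere is $1$. Then $T=\sum_ia_i^{\otimes q}$ is admissible. Take $x_1=\dots=x_q=u$, and let $\pE$ vanish on multiples of $\|u\|^2-1$. Since $N_{0,M}(u)\le1$, inequality~\eqref{eq:S} gives $\pE f\le Cd^{q\beta+q\delta/2}$. Choose $\beta$ and $\delta$ so that this exponent is at most $\gamma$. \qed

\section{Robust Mean Estimation with Unknown Covariance}\label{sec:mean}

In the analysis we take $\mu=0$ and $\sigma=1$. Let $X_1,\dots,X_n$ be the clean sample and $Y_1,\dots,Y_n$ its corrupted version. We use the following result.

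\begin{theorem}[{\cite[Proposition 1.6]{DKP20}}]\label{thm:dkp}
Suppose that $\eps+\log(1/\tau)/n$ is below a universal constant. There is a polynomial-time estimator that, given an $\eps$-corrupted sample from a distribution with unknown covariance $\Sigma$, has error
\[
O\bigl(\sqrt{\tr(\Sigma)/n}+\sqrt{\|\Sigma\|\eps}+\sqrt{\|\Sigma\|\log(1/\tau)/n}\bigr)
\]
with probability at least $1-\tau$.
\end{theorem}

\subsection{Stability of the Inliers}

\begin{lemma}\label{lem:stable}
Under the assumptions of Theorem~\ref{thm:mean}, with probability $1-e^{-\Omega(\eps n)}$ there is $w^*\in\Delta_{n,\eps}$ such that $\sum_iw_i^*\ip{X_i,v}^q\le5$ for all unit $v$.
\end{lemma}

\begin{proof}
Jensen's inequality gives $\E\|X\|^q\le d^{q/2}$. So the norm of $X$ exceeds $R=\sqrt d\,(8/\eps)^{1/q}$ with probability at most $\eps/8$. By a Chernoff bound, the set $S=\{i:\|X_i\|\le R\}$ omits at most $\eps n/2$ indices, except with probability $e^{-\Omega(\eps n)}$.

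Let $\mathcal C$ be the convex hull of $\{v^{\otimes q}:\|v\|=1\}$. It has an $R^{-q}$-net $\mathcal N\subseteq\mathcal C$ in Frobenius norm with $\log|\mathcal N|\le d^q\log(3R^q)$. For $B\in\mathcal N$, the variable $\phi=\ip{B,X^{\otimes q}}$ is nonnegative with mean at most $1$. Chernoff bounds show that, except with probability $e^{-\Omega(\eps n)}$,
\[
|\{i:\phi_i>8/\eps\}|\le\eps n/2\qquad\text{and}\qquad\frac1n\sum_i\min(\phi_i,8/\eps)\le2 .
\]
The lower bound on $n$ permits a union bound over $\mathcal N$.

Given $B'\in\mathcal C$, pick a nearest $B\in\mathcal N$, and let $w$ be uniform on the indices of $S$ with $\phi_i\le8/\eps$. Then $w\in\Delta_{n,\eps}$ and
\[
\sum_iw_i\ip{B',X_i^{\otimes q}}\le\frac2{1-\eps}+1\le5 .
\]
By the minimax theorem, a single $w^*$ works for every $B'\in\mathcal C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mean}}

Let $c_1>0$ be a small constant. If $\log(1/\tau)\ge c_1\eps n$, then Theorem~\ref{thm:dkp} already gives error $O(\sqrt{\log(1/\tau)/n})$, because $d/n\le\eps^2$. Otherwise, Lemma~\ref{lem:stable} holds with probability at least $1-\tau/3$, and we proceed as follows.
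\begin{enumerate}
\item Use Theorem~\ref{thm:dkp}, with failure probability $\tau/3$, to find $\nu$ with $\|\nu\|=O(1)$.
\item Find $\widehat w\in\Delta_{n,2\eps}$ minimizing $\sos_L\bigl(\sum_iw_i\ip{Y_i-\nu,u}^q\bigr)$, with $L$ as in Theorem~\ref{thm:cert}. This is a semidefinite program.
\item Return $\widehat\mu=\sum_i\widehat w_iY_i$.
\end{enumerate}
Restricting $w^*$ to the uncorrupted indices and renormalizing gives an element of $\Delta_{n,2\eps}$ whose $q$-th moments about $\nu$ are $O(1)$. By Theorem~\ref{thm:cert}, the optimum in the second step is $O(d^\gamma)$. Consequently
\begin{equation}\label{eq:what}
\sum_i\widehat w_i\ip{Y_i,v}^q=O(d^\gamma)\qquad\text{for all unit }v .
\end{equation}

Let $h=\eps^{-1/q}$ and $\psi(z)=\max(-h,\min(z,h))$, so that $|z-\psi(z)|\le z^q/h^{q-1}$. By~\eqref{eq:what},
\[
\Bigl|\ip{\widehat\mu,v}-\sum_i\widehat w_i\psi(\ip{Y_i,v})\Bigr|=O(d^\gamma\eps^{1-1/q}).
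\]
The weighted corrupted sample is within total variation distance $3\eps$ of the clean sample. So the weighted sum above is within $6\eps h$ of $\frac1n\sum_i\psi(\ip{X_i,v})$. Also $|\E\psi(\ip{X,v})|\le h^{1-q}=\eps h$.

Finally, $\psi$ is $1$-Lipschitz and bounded by $h$, and $\E\psi(\ip{X,v})^2\le1$. Symmetrization, contraction and Talagrand's inequality, applied as in~\cite[Section 2.2]{DKP20}, show that with probability $1-\tau/3$,
\[
\sup_{\|v\|=1}\Bigl|\frac1n\sum_i\psi(\ip{X_i,v})-\E\psi(\ip{X,v})\Bigr|=O\Bigl(\sqrt{\frac dn}+\sqrt{\frac{\log(1/\tau)}n}+\frac{h\log(1/\tau)}n\Bigr).
\]
The first and last terms are $O(\eps h)$, and $\eps h=\eps^{1-1/q}$. Adding the bounds proves the theorem. \qed

\section{Clustering under Finite Moments}\label{sec:cluster}

We project to dimension $K$, where the loss in Theorem~\ref{thm:cert} is only $K^\gamma$. There we compute a short list of candidate means, and then remove the spurious ones.

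\subsection{List Decoding}

Fix $Y_1,\dots,Y_n$, an integer $m\le n$, a number $B>0$ and a multiple $L$ of $q$. Call $\mu$ \emph{certified} if some $G\subseteq[n]$ of size $m$ satisfies
\[
\sos_L\Bigl(\frac1m\sum_{i\in G}\ip{Y_i-\mu,u}^q\Bigr)\le B^q .
\]

\begin{lemma}\label{lem:list}
Let $\theta=m/n$. For constant $L$, one can compute in polynomial time a list of at most $2/\theta$ points such that every certified $\mu$ is within $10B(2/\theta)^{1/q}$ of the list.
\end{lemma}

\begin{proof}
Consider variables $w_1,\dots,w_n$, a vector $\nu$ and a square matrix $P$. Impose $w_i^2=w_i$, $\sum_iw_i=m$, and the following identity of polynomials in $u$:
\[
\|u\|^{L-q}\Bigl(B^q\|u\|^q-\frac1m\sum_iw_i\ip{Y_i-\nu,u}^q\Bigr)=\|Pu^{\otimes L/2}\|^2 .
\]
Among pseudo-expectations of a large constant degree that satisfy these equations, choose one minimizing $\|\pE w\|$.

Let $\mu$ be certified by $G$. Then $w=1_G$ and $\nu=\mu$ extend to a true solution. Optimality over a convex set gives $\ip{\pE w,1_G}\ge\|\pE w\|^2\ge m^2/n$. Thus $\omega=\frac1m\sum_{i\in G}w_i^2$ satisfies $\pE\omega\ge\theta$.

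Put $\xi=\nu-\mu$, and write $f\preceq f'$ if $f'-f$ is a sum of squares modulo the equations. Nonnegative binary forms are sums of squares, so
\[
\ip{\xi,u}^q\preceq2^{q-1}\bigl(\ip{Y_i-\nu,u}^q+\ip{Y_i-\mu,u}^q\bigr).
\]
Multiply by $w_i\|u\|^{L-q}/m$ and sum over $G$. Using both certificates, and the fact that $w_i$ and $1-w_i$ are squares modulo the equations, we get
\[
\omega\|u\|^{L-q}\ip{\xi,u}^q\preceq(2B)^q\|u\|^L .
\]
Substitute $u=\xi$ and multiply by $\omega^{L/q}$. With $Z=\omega\|\xi\|^q$, this reads $Z^{L/q+1}\preceq(2B)^qZ^{L/q}$. Fact~\ref{fact:pe}(iii) then gives $\pE Z\le(2B)^q$.

The numbers $\pi_i=\pE w_i/m$ form a probability vector. When $\pi_i>0$, set $\nu_i=\pE[w_i\nu]/\pE w_i$. Cauchy--Schwarz and Fact~\ref{fact:pe}(iii), applied to $\pE$ reweighted by $w_i$, give $\|\nu_i-\mu\|^q\le\pE[w_i\|\xi\|^q]/\pE w_i$. Hence
\[
\sum_{i\in G}\pi_i\|\nu_i-\mu\|^q\le(2B)^q,\qquad\sum_{i\in G}\pi_i\ge\theta .
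\]
So the points $\nu_i$ within $\rho=2B(2/\theta)^{1/q}$ of $\mu$ have $\pi$-mass at least $\theta/2$.

Call $\nu_i$ heavy if the ball of radius $2\rho$ around it has $\pi$-mass at least $\theta/2$. Return a maximal set of heavy points at pairwise distance greater than $4\rho$. Their balls are disjoint, so there are at most $2/\theta$ of them. Every $\nu_i$ within $\rho$ of $\mu$ is heavy, so $\mu$ is within $5\rho$ of the list.
\end{proof}

\subsection{Reducing the Dimension}

\begin{lemma}\label{lem:svd}
In the setting of Theorem~\ref{thm:cluster}, one can compute from $\mathrm{poly}(d\sigma/\alpha)$ samples a subspace $U$ of dimension at most $K$ such that, with probability $0.99$, every mean is within distance $4$ of $U$.
\end{lemma}

\begin{proof}
We may assume that $d>K$. Write $X_i=\mu_{j(i)}+Z_i$. Let $\widehat\alpha_j$ be the fraction of samples from component $j$, and let $\bar Z_j$ be the average of their $Z_i$. Since $\E\|Z_i\|^4\le\sigma^4d^2$, Chebyshev's inequality shows that with probability $0.99$,
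\[
\widehat\alpha_j\ge\alpha/2,\qquad\|\bar Z_j\|^2\le\alpha\quad\text{for all }j,\qquad\Bigl\|\frac1n\sum_iZ_iZ_i^T-I\Bigr\|\le\alpha .
\]
Let $U$ be spanned by the top $K$ eigenvectors of $S=\frac1n\sum_iX_iX_i^T$. On the orthogonal complement of the means, the quadratic form of $S$ is at most $1+\alpha$. So its $(K+1)$-th eigenvalue is at most $1+\alpha$. For a unit vector $v\perp U$,
\[
1+\alpha\ge v^TSv=\sum_j\widehat\alpha_j\bigl(\ip{\mu_j+\bar Z_j,v}^2-\ip{\bar Z_j,v}^2\bigr)+\frac1n\sum_i\ip{Z_i,v}^2 .
\]
Thus $\widehat\alpha_j\ip{\mu_j+\bar Z_j,v}^2\le3\alpha$, and $|\ip{\mu_j,v}|\le\sqrt6+1\le4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cluster}}

\paragraph{Computing a list.}
Draw $n$ fresh samples, project them onto $U$, and put $m=\lfloor\alpha n/5\rfloor$. Take $n$ to be a large enough polynomial in $1/\alpha$. With probability $0.99$, every component contributes at least $2m$ points.

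Let $Z_1,\dots,Z_{2m}$ be the first $2m$ projected points of one component, centered at its projected mean. Each has norm above $R=2\sigma\sqrt K$ with probability at most $1/16$. The average of the tensors $Z_i^{\otimes q}1\{\|Z_i\|\le R\}$ has Frobenius variance at most $R^{2q}/(2m)$. So, with probability $0.99$ and for all components at once, at least $m$ of these points have norm at most $R$, and this average is within $\sigma^q$ of its expectation. Any $m$ of the short points then satisfy $\frac1m\sum\ip{Z_i,v}^q\le4\sigma^q$ for all unit $v$.

By Theorem~\ref{thm:cert} in dimension at most $K\le1/\alpha$, every projected mean is certified with $B=O(\sigma\alpha^{-\gamma})$. Apply Lemmas~\ref{lem:list} and~\ref{lem:svd}, and recall that $\sigma\ge1$. We obtain a list of at most $\ell=12/\alpha$ points. For each $j$ it contains a point $c_j$ with
\[
\|c_j-\mu_j\|\le\rho',\qquad\rho'=O(\sigma\alpha^{-1/q-\gamma}).
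\]

\paragraph{Pruning the list.}
Let $\lambda=\rho'+\sigma(8\ell)^{1/q}$. For a list element $c$, let $P_c$ be the set of $x$ such that $\ip{x-c,c'-c}\le\lambda\|c'-c\|$ for every list element $c'$. By Markov's inequality, a sample from component $j$ exceeds $c_j$ by $\lambda$ or more in any one fixed direction with probability at most $1/(8\ell)$. This has two consequences.
\begin{itemize}
\item By a union bound, $P_{c_j}$ has mixture probability at least $7\alpha/8$.
\item If $\|c-c_j\|\ge2\lambda$ for all $j$, then $P_c$ has probability at most $1/(8\ell)\le\alpha/8$ under every component.
\end{itemize}
Using fresh samples, estimate all these probabilities to within $\alpha/4$, with success probability $0.99$. Keep the elements whose estimate is at least $\alpha/2$. Every $c_j$ is kept, and every kept element is within $3\lambda$ of some mean.

Choose $C$ so that $\Delta\ge30\lambda$. Two kept elements then belong to the same mean exactly when they are within $6\lambda$ of each other. Return one element $\widehat\mu_j$ from each group, so that $\|\widehat\mu_j-\mu_j\|\le\Delta/10$.

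If a sample from component $j$ is at least as close to $\widehat\mu_{j'}$ as to $\widehat\mu_j$, then it exceeds $\mu_j$ by at least $0.3\Delta$ in the direction of $\widehat\mu_{j'}-\widehat\mu_j$. The probability that this happens for some $j'\ne j$ is at most $K(\sigma/(0.3\Delta))^q\le(0.3C)^{-q}$, which is at most $0.01$ for large $C$. \qed

\section{Odd and Fractional Moments}\label{sec:lower}

This section proves Theorem~\ref{thm:lower}. The outliers are placed so that the first $q+1$ moments reveal nothing. The number of points is large enough for the inliers to have bounded empirical $k$-th moments, but too small to detect the moment of order $q+2$.

\subsection{The Testing Problem}

Let $n=\lceil d^{k/2}\rceil$, $\eta=\eps/100$ and $h=c_0\eta^{-1/q}$, for a small constant $c_0\le1$. Note that $h\to\infty$ and $\eta n\to\infty$. Let $b$ equal $h$ with probability $2^{q+1}/(2^{q+1}+1)$, and $-2h$ otherwise. Then $\E b\ge2h/3$ and $\E b^{q+1}=0$. Let $A_1$ be the law of $b$ plus an independent standard Gaussian. The monic Hermite polynomials satisfy $\E_{A_1}\mathrm{He}_j=\E b^j$.

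Let $\varphi$ be the standard Gaussian density. There is a unique polynomial $P$ of degree at most $q+1$ with
\[
\int_{-1}^1P\varphi=0,\qquad\int_{-1}^1P\,\mathrm{He}_j\,\varphi=-\frac\eta{1-\eta}\,\E b^j\quad(1\le j\le q+1).
\]
The right-hand sides are $O(\eta h^q)=O(c_0^q)$, so $|P|\le1/2$ on $[-1,1]$ when $c_0$ is small. Let $A_0$ have density $(1+P\,1_{[-1,1]})\varphi$, and put $A=(1-\eta)A_0+\eta A_1$. The normalized Hermite coefficients $\widehat A_j=\E_A\mathrm{He}_j/\sqrt{j!}$ vanish for $1\le j\le q+1$. For $j\ge q+2$, Bessel's inequality gives
\begin{equation}\label{eq:hermite}
|\widehat A_j|\le\tfrac12+\eta(2h)^j\le2^{j+1}h^{j-q}.
\end{equation}

Under $\mathbb Q$, the $n$ points are independent standard Gaussians. Under $\mathbb P$, we draw $v$ uniformly from $\{\pm d^{-1/2}\}^d$. The points are then independent, with law $A$ along $v$ and an independent standard Gaussian part orthogonal to $v$. We call a point an inlier or an outlier according to whether it comes from $A_0$ or $A_1$.

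\subsection{Proof of Theorem~\ref{thm:lower}}

\paragraph{Low-degree advantage.}
Let $v'$ be an independent copy of $v$. Expanding the likelihood ratio in Hermite polynomials shows that one plus the squared degree-$D$ advantage equals
\[
\sum_{j_1+\dots+j_n\le D}\E\ip{v,v'}^{j_1+\dots+j_n}\prod_i\widehat A_{j_i}^2\le\Bigl(1+\sum_{j\ge q+2}\widehat A_j^2(D/d)^{j/2}\Bigr)^n .
\]
Here we used Khintchine's inequality $\E|\ip{v,v'}|^m\le(m/d)^{m/2}$.

Set $\kappa=(q+2-k)/2-4a/q$, which is positive. Then $h^4=O(d^{(q+2-k)/2-\kappa})=O(d^{1-\kappa})$. For $D=d^c$ with $c$ small, \eqref{eq:hermite} bounds the inner sum by a convergent geometric series, whose value is $O(h^4(D/d)^{(q+2)/2})$. Multiplied by $n$, this is $O(d^{-\kappa}D^{(q+2)/2})=o(1)$.

\paragraph{Reduction.}
For an $n'\times d$ standard Gaussian matrix, Chevet's inequality and Gaussian concentration bound the $2\to k$ norm by $O(\sqrt d+n'^{1/k})$, with probability $1-o(1)$. So under $\mathbb Q$, the empirical distribution of the points is $(k,O(1))$-bounded. Under $\mathbb P$, the inlier density is at most $3/2$ times the Gaussian density. By rejection sampling, the inliers can be coupled with a subset of $2n$ Gaussian points, with probability $1-o(1)$. Their empirical distribution is therefore also $(k,O(1))$-bounded.

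Let $\bar X$ be the average of all the points. Run the estimator on independent uniform draws from the points, and declare $\mathbb P$ if $\|\widehat\mu-\bar X\|>\eta h/4$. For $c$ small, the guaranteed error of the estimator is below $\eta h/8$. Under $\mathbb Q$ it is estimating $\bar X$, so the test errs with probability at most $0.01+o(1)$.

Under $\mathbb P$, Markov's inequality shows that at most an $\eps$ fraction of the draws are outliers, except with probability $0.01+o(1)$. The input is then an $\eps$-corrupted sample from the empirical distribution of the inliers, whose mean we call $\bar X_{\rm in}$. By the law of large numbers,
\[
\ip{\bar X-\bar X_{\rm in},v}=(1+o(1))\,\eta\,\E b\ge\eta h/2
\]
with probability $1-o(1)$. So the test errs with probability at most $0.02+o(1)$. \qed

\section{Conclusions and Open Problems}

A bound on an even moment suffices for nearly optimal polynomial-time robust mean estimation at polynomially small contamination rates. It also suffices for nearly optimal clustering of isotropic mixtures in any dimension. We have not removed the factor $d^\gamma$, and the degree in Theorem~\ref{thm:cert} grows very quickly as $\gamma\to0$. The main question left open is whether degree $d^\eta$, for an arbitrarily small $\eta>0$, gives a constant factor. That would yield the optimal error at constant $\eps$ in subexponential time. For $k$ that is not an even integer, the polynomial-time rate for $\eps$ below the range of Theorem~\ref{thm:lower} is also open.

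\appendix
\section{Tools for Pseudo-Expectations}\label{app:tools}

\begin{fact}\label{fact:pe}
The following hold whenever the degree of $\pE$ is at least twice the degree of the polynomials to which it is applied.
\begin{enumerate}
\item[(i)] The product $\pE\otimes\pE$, acting on polynomials in two sets of variables, is nonnegative on squares.
\item[(ii)] If $p\ge2$ is a power of two and $l\le p$, then $|\pE f_1\cdots f_l|\le\prod_j(\pE f_j^p)^{1/p}$.
\item[(iii)] If $Z$ is a sum of squares and $r\ge1$ is an integer, then $\pE Z\cdot\pE Z^r\le\pE Z^{r+1}$ and $(\pE Z)^r\le\pE Z^r$.
\end{enumerate}
\end{fact}

\begin{proof}
For (i), the moment matrix of $\pE\otimes\pE$ is the Kronecker square of a positive semidefinite matrix.

For (ii), pad the product with ones until it has $p$ factors. Split it into two halves, apply Cauchy--Schwarz, and use induction on the squared factors.

For (iii), the form $(f,f')\mapsto\pE[Z^{r-1}ff']$ is positive semidefinite, so $(\pE Z^r)^2\le\pE Z^{r-1}\,\pE Z^{r+1}$. If $\pE Z=0$, both claims are trivial. Otherwise all the moments are positive and the ratios $\pE Z^{r+1}/\pE Z^r$ are nondecreasing from $r=0$, which gives both claims.
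\end{proof}

\end{document}
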